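\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{nonumberdefinition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\E}{\mathbb{E}}
\newcommand{\s}{\mathbb{S}}\newcommand{\CP}{\mathbb{CP}}\newcommand{\HP}{\mathbb{HP}}
\newcommand{\la}{\lambda}\newcommand{\ep}{\varepsilon}
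\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\Un}{U}

\title[Weighted curvature and torus actions]{Positive Weighted Sectional Curvature and Torus Actions of Rank $n/7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kennard and Wylie determined the homotopy type of a closed, simply connected $n$--manifold with positive weighted sectional curvature and symmetry rank at least $\frac n4+\log_2 n$. We treat symmetry rank at least $\frac n7+100$. In even dimensions, the manifold has the integral cohomology ring of a sphere or of a complex or quaternionic projective space. In odd dimensions, it is a rational sphere, and it is a topological sphere unless its cohomology has torsion in degree four or six. These results are also new for positive sectional curvature, where they pass Wilking's bound of $\frac n6+1$ and remove the even-dimensional exceptions from his classification. In addition, we show that every homotopy sphere of dimension at least seven admits positive weighted sectional curvature, which answers a question of Kennard and Wylie.
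\end{abstract}

\maketitle

A basic problem in the study of positive curvature is to decide how much symmetry is needed to determine the topology of a manifold. One standard measure of symmetry is the symmetry rank, the largest dimension $r$ of a torus acting effectively by isometries. For a closed, simply connected, positively curved manifold $M^n$, Grove and Searle \cite{GS94} proved that $r\leq\lfloor\frac{n+1}2\rfloor$ and classified the case of equality. Wilking \cite{Wil03} obtained a homotopy classification for $r\geq\frac n4+1$ and $n\geq10$.

The smallest rank for which we know of a cohomology classification without further assumptions is also due to Wilking. If $r\geq\frac n6+1$ and $n\geq6000$, he shows that $M$ has the integral cohomology of $\s^n$, $\CP^{n/2}$, or $\HP^{n/4}$, with two possible exceptions. For $n\equiv2$ or $3\bmod 4$, the cohomology over some fields might instead be that of $\s^2\times\HP^{(n-2)/4}$ or $\s^3\times\HP^{(n-3)/4}$. Later work has reached much smaller ranks, with conclusions about the rational cohomology of fixed-point components, or about that of $M$ in small degrees or under additional hypotheses (see \cite{Ken13,Ken14,AK14,KWW21,NW26}).

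Kennard and Wylie \cite{KW17} extended this subject to the following more flexible curvature condition.

\begin{nonumberdefinition}
Let $X$ be a vector field on $(M,g)$. The triple $(M,g,X)$ has \emph{positive weighted sectional curvature} if one of the following holds for all orthonormal pairs $(V,U)$:
\begin{itemize}
\item $\sec_X^V(U):=\sec(V,U)+\frac12(L_Xg)(V,V)>0$, or
\item $X=\nabla f$ and $\overline\sec_f^V(U):=\sec(V,U)+\Hess f(V,V)+df(V)^2>0$.
\end{itemize}
\end{nonumberdefinition}

They proved a maximal symmetry rank theorem in this setting, which was sharpened in \cite{KWY19}. They also proved a half-maximal symmetry rank theorem: a closed, simply connected $M$ with $r\geq\frac n4+\log_2n$ is a topological sphere or has the tangential homotopy type of $\CP^{n/2}$. Our main result lowers the slope to $\frac17$.

\begin{main}[Classification theorem]\label{thm:A}
Let $(M^n,g,X)$ be a closed, simply connected manifold of positive weighted sectional curvature on which a torus of rank
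\[r\geq\frac n7+100\]
acts effectively by isometries.
\begin{enumerate}
\item If $n$ is even, then $M$ is homeomorphic to $\s^n$, is homotopy equivalent to $\CP^{n/2}$, or has the integral cohomology ring of $\HP^{n/4}$.
\item If $n$ is odd, then $M$ is a rational homology sphere whose integral cohomology is periodic with period four or six. It is homeomorphic to $\s^n$ if $H^4(M;\Z)=H^6(M;\Z)=0$.
\end{enumerate}
\end{main}

Our hypothesis is weaker than that of Kennard and Wylie once $n\geq850$. It is weaker than Wilking's in every dimension $n\geq6000$ covered by his cohomology classification, so the theorem is new even for $X=0$. In even dimensions the conclusion is also stronger than his, since $\s^2\times\HP^{(n-2)/4}$ is excluded over every field. In odd dimensions we exclude $\s^3\times\HP^{(n-3)/4}$ over $\Q$, but we are not able to rule out torsion. We have not tried to optimize the constant $100$.

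One might ask whether the spheres in Theorem \ref{thm:A} must be standard. Our second result shows that they need not be.

\begin{main}[Exotic spheres]\label{thm:B}
Every homotopy sphere of dimension $n\geq7$ carries a metric and a function $f$ with $\overline\sec_f>0$. If $n\equiv1\bmod8$, the exotic Kervaire sphere carries such a metric with symmetry rank at least $\frac{n-1}4$.
\end{main}

For $n\geq937$, these Kervaire spheres satisfy the hypotheses of Theorem \ref{thm:A}. Theorem \ref{thm:B} also settles the motivating question of \cite{KW17}, which asks whether a closed manifold with positive weighted sectional curvature must admit positive sectional curvature. The answer is no, because Hitchin \cite{Hit74} found homotopy spheres in all dimensions $8j+1$ and $8j+2$, $j\geq 1$, that do not even admit positive scalar curvature. The closest earlier results we know are those of Li \cite{Li26}, who constructs positive Bakry--Emery Ricci curvature on all twisted spheres, and Galaz-Garc\'ia \cite{GG26}, who finds positive sectional curvature on certain exotic spheres of dimension $4j+3$.

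The proof of Theorem \ref{thm:A} has two halves. The first is the following (see Definition \ref{def:per} for the terminology).

\begin{main}[Periodicity theorem]\label{thm:C}
Under the hypotheses of Theorem \ref{thm:A}, an integral cohomology class of degree two, four, or six induces periodicity in $M$.
\end{main}

The framework here is Wilking's: one argues by induction on dimension, and error-correcting codes supply fixed-point components to which the connectedness lemma applies. At our rank these components may have codimension about $\frac{2n}7$, so they miss a band of about $\frac n7$ middle degrees. The idea that a large torus can make up for such a gap also goes back to Wilking's cohomology classification. We combine it with the linear programming bound for codes and with a new induction that controls all fixed-point sets of elements of prime order.

The second half decides which periodic rings occur. Its rational part is modeled on work of Kennard, Wiemeler, and Wilking \cite{KWW21}, who build on Hsiang and Su \cite{HS75}. Over the integers there are further rings to exclude, and for one of them we use the commutator in $\pi_6(\s^3)$.

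\smallskip

Section \ref{sec:Background} collects the results we quote, and Section \ref{sec:Examples} contains the examples of Theorem \ref{thm:B}. Sections \ref{sec:Codes} and \ref{sec:Small} prepare for the proof of Theorem \ref{thm:C} in Section \ref{sec:Torus}. We prove Theorem \ref{thm:A} in Section \ref{sec:Rings} and close with some questions in Section \ref{sec:Future}.

\bigskip
\section{Definitions and background}\label{sec:Background}
\bigskip

This section sets up notation and states the known results on which the proofs depend. We write $M^H$ for the fixed-point set of a group $H$ and $M^H_x$ for its component through $x$. The symbol $\F$ denotes a field, and $\Z_q$ denotes a cyclic group of order $q$.

\subsection{Consequences of positive weighted curvature}
The curvature assumption in Theorem \ref{thm:A} is used only through the following statements from \cite{KW17}.

\begin{theorem}[Kennard--Wylie]\label{thm:KW}
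Let $M^n$ be closed and connected with positive weighted sectional curvature. By a fixed-point component we mean one of a group of isometries.
\begin{enumerate}
\item Covers of $M$ and fixed-point components of dimension at least two have positive weighted sectional curvature for a suitable vector field.
\item (Synge) The group $\pi_1(M)$ is finite. If $n$ is odd, $M$ is orientable. If $n$ is even and $M$ is orientable, $M$ is simply connected.
\item (Berger) A torus of isometries has a fixed point if $n$ is even, and it has a subtorus of codimension at most one with a fixed point if $n$ is odd.
\item (Frankel) Two fixed-point components whose dimensions add up to at least $n$ intersect.
\item (Connectedness lemma) The inclusion of a fixed-point component of codimension $k$ is $(n-2k+1)$--connected. For two such components of codimensions $k_1\leq k_2$, the inclusion $N_1\cap N_2\to N_2$ is $(n-k_1-k_2)$--connected.
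\end{enumerate}
\end{theorem}

We also use standard facts about transformation groups (see \cite{Bre72,AP93}). By Smith theory, the fixed-point set of a $p$--group on a compact $\F_p$--acyclic manifold is $\F_p$--acyclic, and on an $\F_p$--homology sphere it is empty or an $\F_p$--homology sphere, possibly two points. For a torus $T$, we have $\chi(Y^T)=\chi(Y)$. The localization theorem says that $H_T^*(Y;\Q)\to H_T^*(Y^T;\Q)$ is an isomorphism modulo $H^*(BT;\Q)$--torsion. For a circle $S$, the map $H_S^*(Y;\F_p)\to H_S^*(Y^{\Z_p};\F_p)$ likewise becomes an isomorphism after inverting a generator of $H^2(BS)$.

\subsection{Strata}
Let $M^n$ be closed, connected, and orientable with positive weighted sectional curvature, and let $T=T^r$ act effectively by isometries. A \emph{stratum} is a component of $M^H$ for a non-trivial closed subgroup $H\subseteq T$. Its \emph{rank} is the dimension of the quotient of $T$ that acts effectively on it. We always regard a stratum as equipped with this action. Note that $r\leq\frac{n+1}2$ by Berger's theorem, and that fixed-point components of subgroups of prime order have even codimension.

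We call a stratum \emph{large} if its codimension is at most $\frac n2-9$. Its inclusion is then $19$--connected, so it has the same fundamental group as $M$ and the same cohomology in degrees at most $18$. By Synge's theorem, a large stratum of even codimension is orientable.

\begin{lemma}\label{lem:maximal}
Let $N$ be maximal among the fixed-point components of subgroups of a given prime order $p$. Then $N$ has rank at least $r-1$. Every maximal stratum is of this form for some $p$, and a circle in $T$ that fixes a maximal stratum acts freely on its normal spheres.
\end{lemma}

\begin{proof}
If the rank were smaller, some $\Z_p\times\Z_p$ would fix $N$. A subgroup of order $p$ would then act trivially on an irreducible summand of the normal space, and so have a larger fixed-point component. The remaining claims hold because a maximal stratum is a fixed-point component of every non-trivial element that fixes it.
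\end{proof}

\subsection{Periodic cohomology}
The following notion comes from \cite{Wil03,Ken13,Ken14}.

\begin{definition}\label{def:per}
Let $Z$ be connected. A class $e\in H^d(Z;\F)$ \emph{induces periodicity up to degree $c$} if multiplication by $e$ from $H^i(Z;\F)$ to $H^{i+d}(Z;\F)$ is surjective for $0\leq i<c-d$ and injective for $0<i\leq c-d$. An integral class does so if its image does for every field. When $Z$ is a closed, orientable manifold of dimension $c$, we simply say that $e$ \emph{induces periodicity}.
\end{definition}

The condition says that the mapping cone of multiplication by $e$ has no cohomology in degrees $d,\ldots,c-1$. For an integral class it therefore suffices to check the fields $\F_p$, and the same surjectivity and injectivity then hold over $\Z$.

\begin{lemma}\label{lem:basic}
Suppose $e\in H^d(Z^n;\F)$ induces periodicity, where $3d\leq n$.
\begin{enumerate}
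\item If $e=0$, then $Z$ is an $\F$--homology sphere. Otherwise multiplication by $e$ is bijective on $H^i$ for all $0\leq i\leq n-d$.
\item If $0\neq e=ab$ with $0<\deg a<d$, then $a$ induces periodicity \cite{Ken13}.
\item Suppose $d\in\{2,4,6\}$. If $H^*(Z;\F)$ agrees in degrees at most six with the cohomology ring of a point, $\CP^\infty$, or $\HP^\infty$, then it is the cohomology ring of $\s^n$, $\CP^{n/2}$, or $\HP^{n/4}$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the definition and Poincar\'e duality, and (3) follows from (1). In (2), multiplication by $a$ is injective on $H^i$ for $i\leq n-d$. Since it commutes with multiplication by $e$, it is injective for all $i\leq n-\deg a$. Surjectivity follows by duality.
\end{proof}

\begin{lemma}[{Wilking \cite[Lemma 2.2]{Wil03}}]\label{lem:Wilking}
Let $N^{n-k}\to M^n$ be an $(n-k-l)$--connected inclusion of closed, oriented manifolds, where $n-k-2l>0$. Over any field, multiplication by the Poincar\'e dual of $N$ is surjective on $H^i(M)$ for $l\leq i<n-k-l$ and injective for $l<i\leq n-k-l$.
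\end{lemma}

\bigskip
\section{Examples}\label{sec:Examples}
\bigskip

In this section we prove Theorem \ref{thm:B}. Nothing here is needed for Theorem \ref{thm:A}. Kennard and Wylie observed that a rapidly growing $f$ gives certain warped products $\R\times N$ positive weighted curvature. We show that the cross section of such a neck can be deformed freely, and that both ends can be closed up. The symmetry between the two ends is the duality $(g,f)\mapsto(e^{-2f}g,-f)$ of Wylie \cite{Wyl15}.

\begin{proposition}\label{pro:twisted}
Let $n\geq3$, and let $\phi$ be a diffeomorphism of $\s^{n-1}$ that commutes with a closed subgroup $G\subseteq\mathrm O(n)$. Then $D^n\cup_\phi D^n$ carries a $G$--invariant metric and a $G$--invariant function $f$ with $\overline\sec_f>0$.
\end{proposition}

\begin{proof}
Let $h_t$ be a smooth family of $G$--invariant metrics on $\s^{n-1}$ that equals the unit round metric for $t\leq0$ and its pullback by $\phi$ for $t\geq1$. On $\R\times\s^{n-1}$, set
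\[h=dt^2+h_t,\qquad g=e^{2a(t)}h,\qquad f=a(t)+b(t).\]
Let $(V,U)$ be $h$--orthonormal. By the formulas for a conformal change, the quantity $W=e^{2a}\,\overline\sec_f^{\,e^{-a}V}(e^{-a}U)$ is given by
\[W=\sec_h(V,U)+\Hess_hb(V,V)+db(V)^2-\Hess_ha(U,U)+da(U)^2+a'b'.\]
Write $\alpha=a'$, $\beta=b'$, $v=dt(V)$, and $w=dt(U)$, so that $v^2+w^2\leq1$.

On $[0,1]$ we take $\alpha=\beta=R$ for a constant $R\geq1$. Then
\[W=\sec_h(V,U)+R\big(\Hess_ht(V,V)-\Hess_ht(U,U)\big)+R^2(1+v^2+w^2),\]
which is positive if $R$ is large. Outside $[0,1]$, the metric $h$ is a round cylinder, and
\[W=(1-v^2-w^2)(1+\alpha\beta)+v^2\big(\beta'+\beta(\alpha+\beta)\big)+w^2\big(-\alpha'+\alpha(\alpha+\beta)\big).\]
There it suffices to arrange that
\begin{equation}\label{eqn:ODE}
1+\alpha\beta>0,\qquad\beta'+\beta(\alpha+\beta)>0,\qquad\alpha'<\alpha(\alpha+\beta).
\end{equation}

We first construct a solution on the whole line. For $t\leq1$, let $\beta=\tanh t$, and choose $\alpha>0$ with $\alpha'<0$ and $\alpha\geq-\tanh t$, with equality for $t\leq-1$. The first two expressions in \eqref{eqn:ODE} coincide and are positive since $|\alpha|,|\beta|<1$. The third inequality holds since $\alpha+\beta\geq0$. For $t\geq1$, continue smoothly with $\beta'\geq0$, $\alpha>0$, and $\alpha'\leq\alpha/2$ until both functions are constantly $R$. Here \eqref{eqn:ODE} holds because $\beta>\frac12$.

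Translate this solution so that it is constant for $t\geq-1$, and use it for $t\leq0$. For $t\geq1$, put $\alpha(t)=\beta(1-t)$ and $\beta(t)=\alpha(1-t)$. This reflection interchanges the last two inequalities in \eqref{eqn:ODE}, so $W>0$ everywhere.

Near either end, $f$ is constant and $g$ is a constant multiple of $\cosh^{-2}(t-t_0)(dt^2+h_t)$ for some $t_0$. This is a punctured cap in a round sphere. Adding the two poles gives the required smooth structure, metric, and function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Smale \cite{Sma62}, every homotopy sphere of dimension at least seven has the form $D^n\cup_\phi D^n$. This proves the first claim.

For the second, we recall a known equivariant description of the Kervaire sphere of dimension $n=4j+1$ (compare \cite{Spe16}). Let $\theta$ be a smooth function equal to $0$ near $0$ and to $2\pi$ on $[1,\infty)$. For $x\in\C^j$, let $\tau(x)\in\Un(j)$ act by $e^{i\theta(|x|)}$ on $\C x$ and trivially on its orthogonal complement. This is the standard clutching function of $\Un(j+1)\to\s^{2j+1}$, so $\tau\oplus1$ is a clutching function for $T\s^{2j+1}$.

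The commutator of the diffeomorphisms $(x,y)\mapsto(x,\tau(x)y)$ and $(x,y)\mapsto(\tau(y)x,y)$ of $\C^j\times\C^j$ has compact support, so it extends to a diffeomorphism $\phi$ of $\s^{4j}$. By the plumbing description of Milnor's pairing, $D^n\cup_\phi D^n$ bounds the plumbing of two copies of $T\s^{2j+1}$. That is, it is the Kervaire sphere (see \cite[Section 2]{CKS18}), which is exotic for $n\equiv1\bmod8$ by \cite{BP66}. Finally, $\tau(Ax)=A\tau(x)A^{-1}$ for $A\in\Un(j)$, so $\phi$ commutes with the diagonal action of $\Un(j)$. We apply Proposition \ref{pro:twisted} with this group, which has rank $j$.
\end{proof}

\bigskip
\section{Involutions and error-correcting codes}\label{sec:Codes}
\bigskip

Suppose a subtorus $T^s\subseteq T$ fixes $x\in M^n$, and let $m=\lfloor n/2\rfloor$. It acts diagonally on $T_xM$, which we identify with $\C^m$ or $\C^m\oplus\R$. As in \cite{Wil03}, this embeds $\Z_2^s\subseteq T^s$ as a linear subspace of $\F_2^m$. The \emph{weight} of an involution $\iota$, meaning the number of its non-zero coordinates, is $\frac12\cod M^\iota_x$.

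We need three estimates. The first is the Plotkin bound. The third is an explicit case of the bound of McEliece, Rodemich, Rumsey, and Welch \cite{MRRW77}, which we prove by the method of \cite{FT05,NS09}.

\begin{lemma}\label{lem:codes}
Let $C\subseteq\F_2^m$ be a subspace of dimension $s$. In each of the following cases, $C$ has a non-zero element with the stated property.
\begin{enumerate}
\item If $1\leq j\leq s$, its weight is at most $\frac{2^{j-1}}{2^j-1}(m-s+j)$.
\item If $s\geq\frac m4+13$ and the coordinates are divided into blocks of sizes $m_1\geq11$ and $m_2$, its weights on the two blocks are at most $\frac{m_1}2-5$ and $\frac{m_2}2$.
\item If $s\geq\frac{2m}7+84$, its weight is less than $\frac{2m}7+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a $j$--dimensional subspace on which $s-j$ coordinates vanish, and average over its non-zero elements.

For (2), let $l_1=\lfloor3m_1/4\rfloor-8$ and $l_2=\lfloor3m_2/4\rfloor$. Since $m-l_1-l_2\leq s-3$, there is a three-dimensional subspace supported on $l_i$ coordinates of the $i$th block for $i=1,2$. Suppose each of its seven non-zero elements has weight greater than $2l_i/3$ on some block $i$, and color the element by such an $i$. Every two-coloring of the Fano plane has a monochromatic line. But the three elements of a line have total weight at most $2l_i$ on the $i$th block. This contradiction proves (2).

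For (3), note that $m\geq118$. Let $\rho=\lceil0.0497m\rceil+16\leq\frac m2$, let $B\subseteq\F_2^m$ be the set of elements of weight at most $\rho$, and let $A$ be the adjacency operator of the cube $\F_2^m$. The matrix entry of $A$ between the normalized indicator functions of weights $i-1$ and $i$ is $\sqrt{i(m-i+1)}$. Comparing the weights $\rho-17,\ldots,\rho$ with a path on $18$ vertices, we see that the largest eigenvalue $\la$ of the graph induced on $B$ satisfies
\[\la\geq2\cos(\pi/19)\sqrt{0.0497\cdot0.9503}\;m>0.4287m>\tfrac{3m}7.\]
Let $\psi\geq0$ be a corresponding eigenfunction, extended by zero, and set $\Psi(x)=\sum_{c\in C^\perp}\psi(x+c)$. Then $A\Psi\geq\la\Psi$. The Fourier transform of $\Psi$ is supported on $C$, and $A$ acts on a character of weight $w$ by $m-2w$. If $\delta$ is the least non-zero weight in $C$ and $\E$ denotes the average over the cube, it follows that
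\[\la\,\E\Psi^2\leq\E(\Psi A\Psi)\leq(m-2\delta)\,\E\Psi^2+2\delta(\E\Psi)^2.\]
Suppose $\delta\geq\frac{2m}7+1$. Then $\la-m+2\delta\geq2$, so $\E\Psi^2\leq m(\E\Psi)^2$. By the Cauchy--Schwarz inequality, the support of $\Psi$ has at least $2^m/m$ elements. It has at most $2^{m-s}|B|$ elements, so
\[2^s\leq m|B|\leq m\cdot19^\rho\,(20/19)^m.\]
Since $\rho\leq0.0497m+17$ and $\log_2m\leq0.0005m+11$, we obtain $s<0.2857m+84$. This contradicts the assumption on $s$.
\end{proof}

\begin{corollary}\label{cor:large}
If a subtorus fixing $x\in M^n$ contains a subgroup $\Z_2^s$ with $s\geq\frac n7+10$, then $M_x^\iota$ is a large stratum for some involution $\iota\in\Z_2^s$.
\end{corollary}

\begin{proof}
Part (1) with $j=2$ gives $\cod M^\iota_x\leq\frac43\left(\frac n2-\frac n7-8\right)\leq\frac n2-9$.
\end{proof}

\bigskip
\section{The connectedness lemma and periodicity in small degrees}\label{sec:Small}
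\bigskip

In this section, $M^n$ is closed, connected, and orientable with positive weighted sectional curvature, and $T^r$ acts effectively by isometries. We first show that periodicity spreads from small degrees to all degrees if some stratum has small codimension. A rational version appears in \cite{AK14}.

\begin{lemma}\label{lem:extend}
Suppose $M$ has an orientable stratum of codimension $k$. If $x\in H^d(M;\F)$ induces periodicity up to degree $2k+d\leq n$, then $x$ induces periodicity.
\end{lemma}

\begin{proof}
By the connectedness lemma and Lemma \ref{lem:Wilking}, multiplication by the Poincar\'e dual of the stratum is a bijection $H^i\to H^{i+k}$ for $k\leq i\leq n-2k$. Multiplication by $x$ commutes with it, and is surjective on $H^0$ and bijective on $H^i$ for $0<i<2k$. By induction on $i$, it is bijective for $0<i\leq n-k-d$. By Poincar\'e duality, it is also bijective for $k\leq i<n-d$ and injective for $i=n-d$. These ranges cover all degrees since $k\leq n-k-d$.
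\end{proof}

Next we produce periodicity in small degrees, by a descent of the kind used in \cite{Wil03,Ken14}. It will be important that $M$ need not be simply connected.

\begin{proposition}\label{pro:small}
Suppose $r\geq\frac n\kappa+90$, where $\kappa\in\{4,7\}$. There is an orientable manifold $L^\ell$, equal to $M$ or to a stratum, with the following properties.
\begin{enumerate}
\item The inclusion $L\to M$ is $19$--connected, $\ell\equiv n\bmod2$, and $\ell\geq179$.
\item There are transversely intersecting strata $N_1,N_2\subseteq L$ of the same even codimension $k<\kappa$. Each $N_i$ is fixed by a circle $S_i$ in the torus acting on $L$, and $S_i$ acts freely on the normal spheres of $N_i$.
\item The Poincar\'e dual $e_i\in H^k(L;\Z)$ of each $N_i$ induces periodicity in $L$.
\end{enumerate}
Moreover, $e_1$ extends to a class in $H^k(M;\Z)$ whose pullback to any connected cover of $M$ induces periodicity up to degree $18$.
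\end{proposition}

\begin{proof}
Among $M$ and its strata, consider those that are orientable, have $19$--connected inclusion, have dimension $\ell\equiv n\bmod2$, and have rank at least $\frac\ell\kappa+90$. Let $L$ be one of least dimension. Its rank is at most $\frac{\ell+1}2$, so (1) holds. By minimality and Lemma \ref{lem:maximal}, every large maximal stratum of $L$ is fixed by a circle and has even codimension less than $\kappa$.

Choose $x\in L$ fixed by a subtorus $T'$ of codimension at most one. Suppose we have found $j\leq3$ large maximal strata of $L$ that are pairwise transverse at $x$. Their normal spaces involve at most nine weights, so the involutions in $T'$ acting trivially on these spaces generate a group $\Z_2^s$ with $s\geq\frac\ell7+80$. By Corollary \ref{cor:large}, one of them has a large fixed-point component at $x$. A maximal stratum containing this component is transverse to the previous ones. In this way we obtain four such strata, and two of them have the same codimension $k$. Together with Lemma \ref{lem:maximal}, this gives (2).

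By the connectedness lemma, $N_1\cap N_2\to N_2$ is $(\ell-2k)$--connected. In particular, $N_1\cap N_2$ is connected of dimension $\ell-2k$, and the intersection is transverse everywhere. Lemma \ref{lem:Wilking} with $l=0$ shows that $e_1|_{N_2}$ induces periodicity in $N_2$. Since $N_2\to L$ is $(\ell-2k+1)$--connected, $e_1$ induces periodicity in $L$ up to degree $\ell-2k$, and so in all degrees by Lemma \ref{lem:extend}. The same holds for $e_2$.

Finally, the preimages of $N_1\cap N_2\subseteq N_2\subseteq L$ in a connected cover of $M$ are closed and connected, and their inclusions have the same connectivity as before. The same application of Lemma \ref{lem:Wilking} gives the last claim.
\end{proof}

\bigskip
\section{Torus actions and periodicity in all degrees}\label{sec:Torus}
\bigskip

We now prove Theorem \ref{thm:C}. The degrees not reached by the connectedness lemma are handled by the next lemma, which involves no curvature. It rests on the familiar fact that the cohomology of a space with an almost free $T^s$--action is spread over a range of at least $s$ degrees.

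\begin{lemma}\label{lem:gap}
Let $T^s$ act smoothly, with a fixed point, on a closed, connected, orientable manifold $P$, where $s\geq1$. Assume that
\begin{itemize}
\item $P^G$ is an $\F_p$--homology sphere for every $G\subseteq T^s$ of order $p$, and
\item the degrees $0<i<\dim P$ with $H^i(P;\F_p)\neq0$ lie in an interval of length less than $s$.
\end{itemize}
Then $P$ is an $\F_p$--homology sphere.
\end{lemma}

\begin{proof}
We use coefficients in $\F_p$. Let $Z$ be the complement of a small, invariant, open ball about a fixed point. Then $\tilde H^*(Z)$ is the part of $H^*(P)$ in degrees $0<i<\dim P$. Each of the finitely many sets $Z^G$ is acyclic, and by Smith theory so is every intersection of them. By the Mayer--Vietoris sequence their union $Z_0$ is acyclic, so $H^*(Z,Z_0)\cong\tilde H^*(Z)$.

The isotropy groups outside $Z_0$ are finite of order prime to $p$, so $H^*_{T^s}(Z,Z_0)$ is finite-dimensional. The principal bundle over the Borel construction gives a spectral sequence
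\[H^*_{T^s}(Z,Z_0)\otimes H^*(T^s)\Longrightarrow H^*(Z,Z_0).\]
Suppose the first factor is non-zero, with lowest degree $a$ and highest degree $b$. The two corner terms survive, so $H^*(Z,Z_0)$ is non-zero in degrees $a$ and $b+s$. This contradicts the second assumption. Hence $\tilde H^*(Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We argue by induction on $n$. The hypothesis is vacuous for $n<279$, since $r\leq\frac{n+1}2$.

Suppose first that some maximal stratum has codimension at most six. Proposition \ref{pro:small} with $\kappa=7$ gives periodicity up to degree $18$, and Lemma \ref{lem:extend} completes the proof. We may therefore assume that all strata have codimension at least seven. Every stratum of rank at least $r-1$ then satisfies the rank hypothesis of the theorem.

Suppose next that some maximal stratum has codimension $k\leq\frac{n-6}4$. It is simply connected, so the induction hypothesis applies to it. The resulting class extends to $M$ and induces periodicity up to degree $n-2k\geq2k+6$, and Lemma \ref{lem:extend} again applies. From now on we assume that
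\begin{equation}\label{eqn:codim}
\text{every stratum has codimension greater than }\tfrac{n-6}4.
\end{equation}
Fix a point $x$ that is fixed by a subtorus $T'$ of rank at least $r-1$.

\smallskip
\emph{Step 1: Some $y\in H^2(M;\Z)$ induces periodicity up to degree $18$.}

Set $M_0=M$. For $i=0,1,2$, let $M_{i+1}=(M_i)^\iota_x$, where $\iota\in T'$ is an involution that acts non-trivially on $M_i$ and minimizes the codimension. By minimality, an involution in $T'$ that fixes $M_{i+1}$ acts on $M_i$ either trivially or as $\iota$ does. It follows inductively that the involutions in $T'$ fixing $M_i$ generate a group $\Z_2^i$. Hence $M_3$ has rank at least $r-4$, and each $M_{i+1}$ is large in $M_i$ by Corollary \ref{cor:large}.

The codimensions at $x$ of the seven involutions in $\Z_2^3$ add up to $4\cod M_3$. By \eqref{eqn:codim}, we have $\dim M_3<\frac{9n}{16}+3$. Therefore
\[\tfrac14\dim M_3+90<\tfrac{9n}{64}+91\leq r-4.\]
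Proposition \ref{pro:small}, applied to $M_3$ with $\kappa=4$, now provides $y$.

\smallskip
\emph{Step 2: Reduction to homology spheres.}

Fix a prime $p$. If $y\equiv0\bmod p$, set $P=M$ and $\hat T=T$. Otherwise, let $P\to M$ be the circle bundle with Euler class $y$. Since $M$ is simply connected, the action lifts (see \cite{HY76}), and $\hat T=T\times\s^1$ acts on $P$. In both cases $H^i(P;\F_p)=0$ for $0<i<18$. It suffices to show that $P$ is an $\F_p$--homology sphere, since $y$ then induces periodicity over $\F_p$.

Write $\hat Z\subseteq P$ for the preimage of a stratum $Z$, and call $Z$ \emph{standard} if $\hat Z$ is an $\F_p$--homology sphere. We record two facts.
\begin{enumerate}
\item[(a)] Let $Z$ be a simply connected stratum of rank at least $r-1$ such that $H^i(\hat Z;\F_p)=0$ for $0<i\leq7$. Then $Z$ is standard. This follows from the induction hypothesis, the Gysin sequence, and Lemma \ref{lem:basic}(3). In particular, every large maximal stratum is standard.
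\item[(b)] If $Z$ is standard and $G\subseteq T$ has order $p$, then each component $F$ of $Z^G$ is standard or a point. Indeed, in the bundle case $G$ acts on the fibers over $F$ by a single character. In either case, $\hat F$ is therefore a fixed-point component in $\hat Z$ of a subgroup of $\hat T$ of order $p$, and Smith theory applies.
\end{enumerate}

By Lemma \ref{lem:codes}(3), there is a maximal stratum $N$ through $x$ of codimension $k<\frac{2n}7+2$. It is large, so it is standard. If $P\neq M$, then $N$ is an $\F_p$--cohomology complex projective space, so $n$ is even. In both cases, the connectedness lemma gives
\begin{equation}\label{eqn:vanish}
H^i(P;\F_p)=0\quad\text{for }0<i\leq n-2k.
\end{equation}

\smallskip
\emph{Step 3: If $G\subseteq T$ has order $p$, every component $F$ of $M^G$ is standard or a point.}

By (b), we may assume that $F$ is maximal among the fixed-point components of subgroups of order $p$. It then has rank at least $r-1$, so $\dim F\geq197$. By Berger's theorem, some $z\in F$ is fixed by a subtorus of rank $r-1$. Apply Lemma \ref{lem:codes}(2) at $z$, with blocks given by $T_zF$ and the normal space of $F$. We obtain an involution $\iota$ such that $F^\iota_z$ has codimension at most $\frac12\dim F-10$ in $F$ and $M^\iota_z$ has codimension at most $\frac n2-10$ in $M$.

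A maximal stratum $N'\supseteq M^\iota_z$ is large, so it is standard. By (b), the component $F'=(N')^G_z$ is standard. Since $F^\iota_z\subseteq F'\subseteq F$, the inclusion $F'\to F$ is $19$--connected. Hence
\[H^i(\hat F;\F_p)=0\quad\text{for }0<i\leq18.\]

Suppose $n$ is even. Then $F$ is orientable: for $p=2$ we have $H^1(F;\F_2)=0$, and for odd $p$ its normal bundle is complex. By Synge's theorem $F$ is simply connected, and (a) applies.

Suppose $n$ is odd, so that $\hat F=F$ and $F$ is orientable. The class on $F$ provided by Proposition \ref{pro:small} vanishes modulo $p$. Every connected cover of $F$ therefore has vanishing $\F_p$--cohomology in degrees $0<i<18$. In particular, no cover has fundamental group $\Z_p$, so $p$ does not divide the order of $\pi_1(F)$. The universal cover has an isometric torus action of the same rank as $F$, so it is an $\F_p$--homology sphere by the induction hypothesis and Lemma \ref{lem:basic}. By the transfer, so is $F$.

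\smallskip
\emph{Step 4: If $\hat G\subseteq\hat T$ has order $p$, then $P^{\hat G}$ is empty or an $\F_p$--homology sphere.}

If $P^{\hat G}$ is non-empty, then $\hat G$ projects isomorphically onto some $G\subseteq T$, and the components of $P^{\hat G}$ are preimages of components of $M^G$.

Suppose $\dim P$ is odd. By Step 3, it suffices to show that $P^{\hat G}$ is connected. Let $\hat F_1$ and $\hat F_2$ be components. By Berger's theorem, there are points $z_i\in F_i$ fixed by a common subtorus of rank $r-2$. Following \cite{AK14}, we apply Lemma \ref{lem:codes}(1) to $T_{z_1}M\oplus T_{z_2}M$. With $j=4$, we obtain an involution $\iota$ such that
\[\cod M^\iota_{z_1}+\cod M^\iota_{z_2}\leq\tfrac{16}{15}(n-r+6)\leq n-18.\]
By Frankel's theorem, these two components coincide, and they form a large stratum. So $z_1$ and $z_2$ lie in a standard maximal stratum $N'$. The fixed-point set of $\hat G$ in $\hat N'$ is a homology sphere of odd dimension, so it is connected. It meets $\hat F_1$ and $\hat F_2$, and hence $F_1=F_2$.

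Suppose $\dim P$ is even, so that $P=M$. Since $k\leq n-2k$, it follows from \eqref{eqn:vanish} that the equivariant Thom class of $N$ in $H^k_T(M;\Q)$ is pulled back from $BT$. It therefore has the same restriction to every point of $M^T$. It is non-zero at the points of $N^T$, which exist by Berger's theorem, and it vanishes outside $N$. Thus $M^T=N^T$, and $\chi(M^G)=\chi(M^T)=\chi(N)=2$. By Step 3, the components of $M^G$ are points and even-dimensional homology spheres. So $M^G$ consists of two points or of one homology sphere.

\smallskip
\emph{Step 5: Conclusion.}

A subtorus of $\hat T$ of rank $r-1$ fixes a point above $x$. By \eqref{eqn:vanish} and Poincar\'e duality, the degrees $0<i<\dim P$ with $H^i(P;\F_p)\neq0$ satisfy $n-2k+1\leq i\leq2k$. The length of this interval is
\[4k-n-1<\tfrac n7+7<r-1.\]
By Step 4 and Lemma \ref{lem:gap}, $P$ is an $\F_p$--homology sphere. Since $p$ was arbitrary, $y$ induces periodicity.
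\end{proof}

\bigskip
\section{Transverse strata and the cohomology ring}\label{sec:Rings}
\bigskip

By Theorem \ref{thm:C}, it remains to compute the cohomology in small degrees. We do this on the manifold $L$ of Proposition \ref{pro:small}.

\begin{theorem}\label{thm:rings}
Let $L^\ell$ be as in Proposition \ref{pro:small}, and assume it is simply connected. If $\ell$ is even, then $L$ has the integral cohomology ring of $\s^\ell$, $\CP^{\ell/2}$, or $\HP^{\ell/4}$. If $\ell$ is odd, then $L$ is a rational homology sphere.
\end{theorem}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Proposition \ref{pro:small} with $\kappa=7$. The cohomology rings of $M$ and $L$ agree in degrees at most $18$, and their dimensions have the same parity. If $n$ is even, Theorems \ref{thm:C} and \ref{thm:rings} and Lemma \ref{lem:basic}(3) show that $M$ has the cohomology ring of one and the same model $\s^n$, $\CP^{n/2}$, or $\HP^{n/4}$ over every field, and hence over $\Z$. In the first case, $M$ is homeomorphic to $\s^n$ by the generalized Poincar\'e conjecture. In the second, a generator of $H^2(M;\Z)$ defines a homotopy equivalence $M\to\CP^{n/2}$.

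If $n$ is odd, the same argument over $\Q$ shows that $M$ is a rational sphere. If the class in Theorem \ref{thm:C} has degree two, then it vanishes over every field, since otherwise $H^n\cong H^1=0$. So $M$ is a homology sphere unless this class is a non-zero element of $H^4(M;\Z)$ or $H^6(M;\Z)$. This proves (2).
\end{proof}

The rest of the section proves Theorem \ref{thm:rings}. If $k=2$, then $e_1$ generates the torsion-free group $H^2(L;\Z)$, and $L$ is an integral sphere or complex projective space by Lemma \ref{lem:basic}. We may therefore assume that $k\in\{4,6\}$ and that $L$ is not an integral homology sphere.

\subsection{The complement of a stratum}
Set $Y_i=L\setminus N_i$ and $K=S_1\times S_2$, and write $H^*(BK)=\Z[u_1,u_2]$. The normal bundle $\nu_i$ of $N_i$ has a complex structure for which $S_i$ acts by scalars. We use it to orient $N_i$, and we write $e=e_1$. By Frankel's theorem, a fixed-point component contained in $Y_i$ has dimension less than $k$.

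The torus $K$ fixes $N_1\cap N_2$, whose inclusion into $L$ is highly connected. In degrees at most $18$, restriction to $N_1\cap N_2$ therefore identifies $H_K^*(L)$ with $H^*(L)[u_1,u_2]$, compatibly with products. In this way we regard classes of small degree on $L$ or $N_i$ as equivariant classes on $L$. The equivariant Thom class of $N_i$ is then
\begin{equation}\label{eqn:Thom}
\tau_i=u_i^{k/2}+c_1(\nu_i)u_i^{k/2-1}+\cdots+e_i.
\end{equation}
It vanishes on $Y_i$, and at a $K$--fixed point of $N_i$ it restricts to the product of the weights of $\nu_i$.

\begin{lemma}\label{lem:complement}
If $e_i\neq0$ over $\F$, then $H^j(L;\F)\to H^j(Y_i;\F)$ is bijective for $j<k$, and $H^j(Y_i;\F)=0$ for $j\geq k$.
\end{lemma}

\begin{proof}
It suffices to show that the Gysin map $H^j(N_i)\to H^{j+k}(L)$ is bijective for all $j\geq0$. For $j<k$, it is multiplication by $e_i$ under the isomorphism $H^j(L)\cong H^j(N_i)$. For $j\geq k$, it is Poincar\'e dual to $H_{\ell-k-j}(N_i)\to H_{\ell-k-j}(L)$, which is bijective by the connectedness lemma.
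\end{proof}

The next lemma plays the role of the $b_3$ lemma in \cite{KWW21}.

\begin{lemma}\label{lem:chi}
If $\ell$ is even, then $\chi(Y_1)>0$, and $H^k(L;\Z)$ is infinite cyclic and generated by $e$.
\end{lemma}

\begin{proof}
Since $L$ is not a homology sphere, $e\neq0$ over some $\F_p$. Suppose $\Z_p\subseteq S_1$ has no fixed point in $Y_1$. Then $H^*_{S_1}(Y_1;\F_p)$ is finite-dimensional, and its top degree is one less than that of $H^*(Y_1;\F_p)$, as in the proof of Lemma \ref{lem:gap}. By Lemma \ref{lem:complement}, it vanishes in degree $k$. So $u_1^{k/2}=c\tau_1$ in $H^k_{S_1}(L;\F_p)$ for some $c\in\F_p$. Forgetting the action gives $ce=0$, so $u_1^{k/2}=0$. This is impossible, because $S_1$ has fixed points.

Hence $Y_1$ contains a component of $L^{\Z_p}$, and by Berger's theorem it contains fixed points of $S_1$. The components of $Y_1^{S_1}$ are orientable of dimension $0$, $2$, or $4$. By Synge's theorem they have positive Euler characteristic, so $\chi(L)-\chi(N_1)=\chi(Y_1)>0$.

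If $L$ were a rational sphere, then so would be $N_1$, and their Euler characteristics would agree. Thus $e\neq0$ over $\Q$. By periodicity, $e$ generates $H^k(L;\Z)$.
\end{proof}

\subsection{Codimension four}
One ring has to be excluded by homotopy theory. The computation is of the kind James \cite{Jam57} used to study homotopy associativity on $\s^3$.

\begin{lemma}\label{lem:James}
Let $N$ be a simply connected manifold whose integral cohomology agrees in degrees at most $18$ with $\Z[y,e]/(y^2-4e)$, where $\deg y=2$. Then no complex vector bundle of rank two over $N$ has $c_1=\pm y$ and $c_2=e$.
\end{lemma}

\begin{proof}
Let $W$ be the unitary frame bundle of such a bundle. By the Gysin sequence, the unit sphere bundle has the cohomology of $\s^2$ through degree $12$, generated by $y$. The space $W$ is a circle bundle over it with Euler class $\pm y$. So $W$ is simply connected, and a generator $\sigma:\s^3\to W$ of $\pi_3(W)\cong\Z$ is $7$--connected.

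The quotient $W/\SU(2)$ is the circle bundle over $N$ with Euler class $\pm y$. It is $2$--connected with $\pi_3\cong\Z_4$. We let $\SU(2)=\s^3$ act on $W$ from the left. After changing the sign of $\sigma$ if necessary, an orbit map $o:\s^3\to W$ is homotopic to $h\mapsto\sigma(h^4)$.

The group $[\s^3\times\s^3,\s^3]$ is a central extension of $\Z^2$ by $\pi_6(\s^3)\cong\Z_{12}$, and the latter is generated by the commutator $c$ of the two projections $g$ and $h$ (see \cite{Jam57}). Composition with $\sigma$ identifies this group with $[\s^3\times\s^3,W]$ as a set. The map $(g,h)\mapsto g\cdot\sigma(h)$ then corresponds to $g^4hc^j$ for some $j$. Substituting $h^4$ for $h$, the identity $g\cdot o(h)=o(gh)$ becomes
\[g^4h^4c^{4j}=(gh)^4=g^4h^4c^{\pm6}.\]
This gives $4j\equiv6\bmod12$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rings} for $k=4$]
There are three cases. In the first two, $e\neq0$ over every field by Lemma \ref{lem:chi}.

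\smallskip
\emph{Case 1: $\ell\equiv0\bmod4$.} Over every field, $b_3=b_{\ell-3}=b_1=0$. So the integral cohomology is torsion-free and lies in even degrees. If $b_2=0$, it is that of $\HP^{\ell/4}$. Otherwise, periodicity and Poincar\'e duality show that $e$ is a product of two classes of degree two over every field. By Lemma \ref{lem:basic}(2), the ring is that of $\CP^{\ell/2}$.

\smallskip
\emph{Case 2: $\ell\equiv2\bmod4$.} Over every field, $b_2=b_{\ell-2}=1$ and $2-b_3=\chi(Y_1)>0$. The rational $b_3$ is even, since $(a,b)\mapsto ab\,e^{(\ell-6)/4}$ is a non-degenerate, skew-symmetric form on $H^3(L;\Q)$. So $\chi(Y_1)=2$, and $b_3=0$ over every field. The integral cohomology therefore has a basis of classes $e^j$ and $ye^j$, where $\deg y=2$ and $y^2=\la e$ for some $\la\in\Z$. If $\la=\pm1$, the ring is that of $\CP^{\ell/2}$. We assume $\la\neq\pm1$ and derive a contradiction.

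By \eqref{eqn:Thom}, there are integers $\gamma_i$ and $\ep=\pm1$ with
\[\tau_1=u_1^2+\gamma_1yu_1+e,\qquad\tau_2=u_2^2+\gamma_2yu_2+\ep e.\]
By Lemma \ref{lem:complement} and the Leray--Hirsch theorem, $H_K^*(Y_1)$ is free on $1$ and $y$. Since $\tau_1$ vanishes there,
\begin{equation}\label{eqn:quadratic}
y^2+\la\gamma_1u_1y+\la u_1^2=0\quad\text{on }Y_1.
\end{equation}
As $\chi(Y_1)\neq0$, there is a $K$--fixed point $z_1\in Y_1$. By \eqref{eqn:quadratic}, we have $y|_{z_1}=bu_1$, where $b$ is an integer root of $t^2+\la\gamma_1t+\la$. Let $b'$ be the other root.

If $\la\gamma_1\neq0$, then $\frac1b+\frac1{b'}=-\gamma_1$ is a non-zero integer and $|bb'|>1$. This forces $b=b'=\pm2$, so $\la=4$ and $\gamma_1=\mp1$. This contradicts Lemma \ref{lem:James}, applied to $\nu_1$. Hence $\la\gamma_1=0$, and $\la\gamma_2=0$ by symmetry. It follows that $\la=-b^2$ and $b\gamma_1=b\gamma_2=0$, and so
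\[e|_{z_1}=-u_1^2,\qquad\tau_2|_{z_1}=u_2^2-\ep u_1^2.\]
Since $\tau_2|_{z_1}\neq0$, the point $z_1$ lies in $N_2$, and $\tau_2|_{z_1}$ is a product of two weights. So $\ep=1$, and the weights of $\nu_2$ at $z_1$ are $u_2+u_1$ and $u_2-u_1$. By symmetry, there is a $K$--fixed point $z_2\in Y_2\cap N_1$ with $e|_{z_2}=-u_2^2$ and $y|_{z_2}=\pm bu_2$.

Recall that $b\neq\pm1$. If an odd prime $p$ divides $b$, set $q=p$. Otherwise $b$ is even, and we set $p=2$ and $q=4$. Let $F_i$ be the fixed-point set of $\Z_p\subseteq S_i$ in $Y_i$. By localization and \eqref{eqn:quadratic},
\[H^*_{S_1}(F_1;\F_p)[u_1^{-1}]\cong\F_p[u_1^{\pm1},y]/(y^2).\]
This ring has no non-trivial idempotents, so $F_1$ is connected. It has even dimension less than four and Euler characteristic two, so it is a $2$--sphere. The weights of $\nu_2$ show that $T_{z_1}F_1\subseteq T_{z_1}N_2$. Thus $F_1\subseteq N_2$, and $S_2$ fixes $F_1$.

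We claim that $\Z_q\subseteq S_1$ also fixes $F_1$. This needs proof only when $p=2$ and $S_1$ rotates $F_1$ with some speed $w\neq0$. Modulo two, $y$ is non-zero in $H^2_{S_1}(F_1)$ and vanishes at $z_1$, so $d=\langle y,[F_1]\rangle$ is odd. The values of $y$ at the two poles differ by $\pm dwu_1$, and they lie in $\{\pm bu_1\}$. So $dw=\pm2b$, and $4$ divides $w$. This proves the claim. The corresponding statements hold for $F_2$.

Let $\Delta\subseteq K$ be the diagonal or antidiagonal circle, chosen so that $y$ has the same restriction to $z_1$ and $z_2$ in $H^*(B\Delta)$. The same is true of $e$, and these two classes generate $H^*_\Delta(L;\Q)$ as an algebra over $H^*(B\Delta;\Q)$. By localization, $z_1$ and $z_2$ lie in the same component of $L^\Delta$.

Finally, let $Z$ be the fixed-point component of $\Z_q\subseteq\Delta$ through $z_1$ and $z_2$. It contains $F_1$ and $F_2$, which are disjoint since $F_1\subseteq N_2$. The fixed subspace of this $\Z_q$ in $T_{z_1}N_2$ is $T_{z_1}F_1$. Since $q\geq3$, exactly one of the weights $u_2\pm u_1$ is trivial on $\Z_q$. So $\dim Z=4$, and the two spheres contradict Frankel's theorem.

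\smallskip
\emph{Case 3: $\ell$ is odd.} We use rational coefficients and suppose $e\neq0$. If $\ell\equiv1\bmod4$, then $b_1=b_{\ell-1}=1$, which is false. So $\ell\equiv3\bmod4$, and duality gives $b_2=0$ and $b_3=1$. The cohomology is generated by $e$ and a class $y$ of degree three, and $\tau_1=u_1^2+e$ and $\tau_2=u_2^2\pm e$.

Since $H_K^*(Y_i)$ is free on $1$ and $y$, the set $F_i=Y_i^K$ has total Betti number two. Its components are closed and orientable of dimension one or three, so it is connected. As in Case 2, we find that $F_1\subseteq N_2$ with normal weights $u_2\pm u_1$, and symmetrically for $F_2$. At a point of $F_i$, the classes $e$ and $y$ restrict to $-u_i^2$ and $0$. So $F_1$ and $F_2$ lie in the same fixed-point component $Z$ of the diagonal circle, and $\dim Z=\dim F_i+2$ for $i=1,2$. If $\dim Z=5$, this contradicts Frankel's theorem. If $\dim Z=3$, then $Z$ has total Betti number at least four by localization, which contradicts the finiteness of $\pi_1(Z)$. Hence $e=0$, and $L$ is a rational sphere.
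\end{proof}

\subsection{Codimension six}
Here we begin with coefficients in $\F_2$, using a special case of the Steenrod square argument in \cite{Ken13}.

\begin{proof}[Proof of Theorem \ref{thm:rings} for $k=6$]
Suppose $e\neq0$ over $\F_2$. We claim that $H^2\cdot H^4\neq0$. Assume not, and let $w_i$ be the Stiefel--Whitney classes of $\nu_1$. The odd ones vanish, $w_6=e$, and $\mathrm{Sq}^ie=w_ie$. Wu's formula gives $\mathrm{Sq}^2w_4=w_2w_4+w_6=e$. By periodicity, $w_4^2=ea$ for some $a\in H^2$. Then
\[e^2=\mathrm{Sq}^4(w_4^2)=\mathrm{Sq}^4(ea)=e(w_4a+w_2a^2)=0,\]
which contradicts periodicity. By the claim and Lemma \ref{lem:basic}(2), $L$ is an $\F_2$--cohomology complex projective space. If $\ell$ is odd, we conclude that $e=0$ over $\F_2$. Then $L$ is a homology sphere over $\F_2$, and hence over $\Q$.

Now let $\ell$ be even. By Lemma \ref{lem:chi}, $H^6(L;\Z)=\Z e$, so $L$ is an $\F_2$--cohomology complex projective space. Thus $H^2(L;\Z)=\Z y$, we have $y^3=\la e$ with $\la$ odd, and $y$ generates the rational cohomology. By Lemma \ref{lem:basic}(2), it suffices to show that $e$ is divisible by $y$ in the integral cohomology ring.

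Rationally, $\tau_1=u_1^3+c_1u_1^2+c_2u_1+e$ is a cubic form in $u_1$ and $y$, and $H^*_{S_1}(Y_1;\Q)=\Q[u_1,y]/(\tau_1)$. The class $y$ restricts to an integer multiple of $u_1$ at each fixed point of $S_1$. By localization, $\tau_1$ divides a product of forms $y-bu_1$ with $b\in\Z$. Hence
\[\tau_1=\prod_{j=1}^3\left(u_1-\frac y{b_j}\right),\qquad b_j\in\Z,\qquad b_1b_2b_3=-\la.\]
The sum $\sum1/b_j$ is an integer, because $c_1\in\Z y$. It is non-zero, because the $b_j$ are odd. Up to order, there are three possibilities:
\begin{enumerate}
\item All $b_j$ are $\pm1$. Then $e=\pm y^3$.
\item $b_1=\pm1$ and $b_3=-b_2$. Then $c_1=\pm y$ and $e=c_1c_2$. This holds integrally, since $H^6(L;\Z)$ is torsion-free.
\item $b_1=b_2=b_3=\pm3$. Then $\la=\pm27$, and $y^2=3c_2$ modulo torsion.
\end{enumerate}
In the first two cases we are done, so it remains to exclude the third. We work modulo torsion and let $z$ generate $H^4$. Write $y^2=\mu z$ and $yz=\eta e$, so that $\mu\eta=\pm27$ and $3$ divides $\mu$. The classes $e^j$, $ye^j$, and $ze^j$ form a basis, and the intersection pairing is unimodular.

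If $\ell\equiv0\bmod6$, unimodularity gives $\eta=\pm1$. Then $y$ induces periodicity over $\F_3$, although $y^3=0$ there. If $\ell\equiv4\bmod6$, it gives $\mu=\pm1$, which is not divisible by three. If $\ell\equiv2\bmod6$, it gives $z^2=\pm ye$. Then $\mu z^2=y^2z=\eta ye$ implies $\mu=\pm\eta$, although $27$ is not a square. Each case is a contradiction.
\end{proof}

\begin{remark}
The tangential refinement in the theorem of Kennard and Wylie comes from a separate, purely topological result of Dessai and Wilking \cite{DW04}. They show that a homotopy $\CP^{n/2}$ with an effective $T^r$--action has standard Pontryagin classes if $n<8r-4$. This inequality holds under the hypotheses of Theorem \ref{thm:A}.
\end{remark}

\bigskip
\section{Future directions}\label{sec:Future}
\bigskip

The classification in Theorem \ref{thm:A} is incomplete in odd dimensions. Our treatment of torsion starts from Lemma \ref{lem:chi}, which needs fixed points outside $N_1$, and Berger's theorem does not provide them when the dimension is odd.

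\begin{question}
Is every odd-dimensional manifold that satisfies the hypotheses of Theorem \ref{thm:A} homeomorphic to a sphere?
\end{question}

A second problem is to lower the slope further. Lemma \ref{lem:gap} requires a stratum of codimension at most about $\frac{n+r}4$. Recent improvements to the bound of \cite{MRRW77}, such as \cite{AG26}, may allow a small gain. However, by the Gilbert--Varshamov bound, the isotropy representation need not contain a suitable involution when $r/n$ is small. Arbitrarily small slopes would therefore call for a different argument.

Finally, the construction in Section \ref{sec:Examples} depends on the term $df(V)^2$ in the definition of $\overline\sec_f$. It leaves the following form of the question of Kennard and Wylie open.

\begin{question}
Does every closed manifold with $\sec_X>0$ admit positive sectional curvature? In particular, do Hitchin's spheres admit $\sec_X>0$?
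\end{question}

\end{document}
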